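\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vmargin=1in,hmargin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mcO}{\mathcal O}
\newcommand{\mcK}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\HH}{H}
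\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title{Special Linear Quotients of the Outer Automorphism Group of a Free Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grunewald and Lubotzky showed that many arithmetic groups are quotients of finite index subgroups of $\Aut(F_n)$. We construct such quotients of the whole group. For every $n\geq 3$, we prove that $\Out(F_n)$ surjects onto $\SL_N(\Z)$ for infinitely many $N$, and likewise onto $\SL_N(q)$ for every fixed prime power $q$. Thus $\Out(F_n)$ has finite simple quotients of Lie type of unbounded rank over every finite field. For each $q$ these quotients separate the elements of $\Out(F_n)$. This is a counterpart, for groups of Lie type, of Gilman's theorem that $\Out(F_n)$ is residually alternating.
\end{abstract}

\section{Introduction}

For $n\geq 3$, the outer automorphism group $\Out(F_n)$ of the free group has two classical families of finite simple quotients. The action on the abelianization of $F_n$ gives the groups $\PSL_n(p)$, or extensions of them of degree two. Gilman showed in 1977 that the action on the normal subgroups with quotient $\PSL_2(p)$ gives infinitely many alternating groups, enough to make $\Out(F_n)$ residually alternating \cite{Gilman}; see also \cite{Evans}. Determining the quotients of $\Aut(F_n)$ is part of Problem 5 on Lyndon's list \cite{Lyndon}, and as far as we know no third infinite family of finite simple quotients has been found. In particular, it has been unknown whether $\Out(F_n)$, for a fixed $n$, has simple quotients of Lie type of unbounded rank. For mapping class groups, such quotients were obtained from quantum representations by Masbaum and Reid \cite{MR} and by Funar \cite{Funar}.

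Much more is known after passing to subgroups of finite index. Using the homology of finite covers of a graph, Grunewald and Lubotzky proved that for every $h\geq 1$, some finite index subgroup of $\Aut(F_n)$ maps onto a finite index subgroup of $\SL_{(n-1)h}(\Z)$ \cite{GL}. Malestein obtained virtual arithmetic quotients from further covers \cite{Mal}. These results do not settle the question above. Inducing a representation from a proper subgroup gives an imprimitive linear group, whose special linear factors are permuted and need not survive as quotients. In this paper we construct arithmetic quotients with no passage to finite index in either the source or the target.

\subsection{New simple quotients of $\Out(F_n)$}

Our first theorem answers the question over every finite field.

\begin{theorem}\label{thm:simple}
Let $n\geq 3$, let $q$ be a prime power, and let $\Sigma\subset\Out(F_n)$ be finite. For infinitely many $N$, there is a surjective homomorphism $\Out(F_n)\to\PSL_N(q)$ which is injective on $\Sigma$.
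\end{theorem}

For example, every nontrivial outer automorphism survives in a quotient of $\Out(F_n)$ of the form $\SL_N(2)$.

\subsection{Main Theorem}

Theorem \ref{thm:simple} follows from a statement which also holds over the integers. For a field, ``modulo a maximal ideal'' has its literal meaning, the ideal being zero.

\begin{theorem}\label{thm:main}
Let $n\geq 3$, let $\mcO$ be either $\Z$ or a finite field, and let $\Sigma$ be a finite set of nontrivial elements of $\Out(F_n)$. For infinitely many $N$, there is a surjective homomorphism
$$\rho\colon\Out(F_n)\to\SL_N(\mcO)$$
such that no element of $\rho(\Sigma)$ is scalar modulo any maximal ideal of $\mcO$.
\end{theorem}

In particular, $\Out(F_n)$ has Zariski dense representations in connected simple algebraic groups of arbitrarily large rank. The last clause of the theorem also controls the images of normal subgroups, such as the kernel of $\Out(F_n)\to\GL_n(\Z)$.

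\begin{cor}\label{cor:normal}
Let $n\geq 3$, and let $\mathcal N$ be a nontrivial normal subgroup of $\Out(F_n)$. For infinitely many $N$, there is a homomorphism $\Out(F_n)\to\SL_N(\Z)$ whose restriction to $\mathcal N$ is surjective.
\end{cor}

\subsection{Invariant coefficients}

We construct a representation $V$ of $F_n$ with finite image which extends to $\Aut(F_n)$ and is absolutely irreducible modulo every maximal ideal. It is a tensor product indexed by all quotients of $F_n$ of certain isomorphism types. The whole group $\Out(F_n)$ then acts on $\HH^1(F_n;V)$, and most of the paper is spent showing that the image is the special linear group.

As in \cite{GL}, we start from automorphisms $x\mapsto rx$, where $r$ acts trivially on $V$ and does not involve the basis element $x$. They act by unipotent matrices whose coefficients come from a proper free factor. The idea of enlarging the set of coefficients by taking commutators of such automorphisms is due to Malestein \cite[Section 5.3.1]{Mal}. The theorems of these two papers do not apply to our $V$. The main theorem of \cite{GL} requires a basis element to act trivially, and \cite{Mal} requires some basis elements to have no nonzero fixed vectors. Neither happens here. Instead we use powers of a single basis element which have distinct prime orders and act on different tensor factors of $V$. Their conjugates commute on $V$, and the resulting relations suffice to carry out the argument integrally, including when $n=3$.

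\subsection{Other related work}

Baumeister, Kielak, and Pierro proved that $\PSL_n(2)$ is the smallest nonabelian quotient of $\Aut(F_n)$ for $n\geq3$ \cite{BKP}. In rank two, Chen, Lubotzky, and Tiep used braid group representations to find finite simple characteristic quotients of $F_2$ \cite{CLT}, and Hanany found such quotients of unbounded rank \cite{Han1}. Those constructions use representations in which the inner automorphisms have large image. For $n\geq 3$, Hanany showed that $\Inn(F_n)$ has virtually unipotent image in every finite-dimensional complex representation of $\Aut(F_n)$ \cite{Han2}. Our homomorphisms are trivial on $\Inn(F_n)$, so they have no bearing on the conjecture that $F_n$ has no finite simple characteristic quotient when $n\geq3$.

\subsection{Outline of paper}

Section \ref{section:reps} defines the representations, lists the conditions we need on $V$, and states two technical theorems bounding the image from above and below. These are proved in Sections \ref{section:upper} and \ref{section:lower}. Section \ref{section:groups} constructs modules satisfying the conditions, and Section \ref{section:proofs} deduces the results of this introduction.

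\section{The representations of $\Out(F_n)$}\label{section:reps}

Throughout, $F=F_n$ with $n\geq3$, and $\mcO$ is $\Z$ or a finite field. We write $[a,b]=aba^{-1}b^{-1}$, and $\ad(w)$ denotes the inner automorphism $g\mapsto wgw^{-1}$. An element of $F$ is \textit{primitive} if it belongs to a basis. Once a basis is chosen, we call its elements \textit{letters}.

\subsection{The action on cocycles}

For a left $F$-module $U$, let $Z(U)$ be the group of cocycles, that is, maps $c\colon F\to U$ with $c(ww')=c(w)+wc(w')$. A cocycle may be prescribed arbitrarily on a basis $X$. For $x\in X$ and $u\in U$, let $d_x(u)$ be the cocycle which sends $x$ to $u$ and the other letters to $0$, and let $A_x$ be the free factor generated by $X-x$. Both depend on $X$. For primitive $z$, let $Z_z(U)$ be the group of cocycles vanishing at $z$. If $z\in X$, then $Z_z(U)=\bigoplus_{x\in X-z}d_x(U)$.

Suppose $V$ is an $\mcO[\Aut(F)]$-module. We make it an $F$-module by letting $w$ act as $\ad(w)$. Then $\Aut(F)$ acts on $Z(V)$ by
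$$(\varphi c)(w)=\varphi\cdot c(\varphi^{-1}(w)).$$
This action sends the coboundary $w\mapsto(w-1)v$ to the coboundary of $\varphi v$. Moreover $(\ad(g)c)(w)=c(w)+(w-1)c(g)$, so inner automorphisms act trivially on cohomology. We obtain
$$\rho\colon\Out(F)\to\GL(H),\qquad H=\HH^1(F;V).$$

\subsection{Conditions on the coefficients}\label{section:conditions}

Our modules are built from the following data.
\begin{itemize}
\item Distinct primes $\ell_1,\dots,\ell_9$.
\item Characteristic subgroups $R_1,\dots,R_9$ of finite index in $F$. We set $G_i=F/R_i$, $R=\bigcap_iR_i$, and $G=F/R$.
\item Modules $V_1,\dots,V_9$ over $\mcO[\Aut(F)]$, each free of finite positive even rank over $\mcO$, such that any automorphism inducing the identity on $G_i$ acts trivially on $V_i$.
\item A positive integer $m$ divisible by every $\ell_i$ and by the exponent of $G$.
\end{itemize}
Let $V=V_1\otimes\dots\otimes V_9$ and $B=\End_\mcO(V)$. We regard the rings $B_i=\End_\mcO(V_i)$ as commuting subrings of $B$. Let $\Delta<\Aut(F)$ consist of the automorphisms inducing the identity on $G$, and let $\Delta_z$ be the stabilizer of $z$ in $\Delta$. Both $R$ and $\Delta$ act trivially on $V$.

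For a primitive element $z$ and $w\in F$, define
$$z_i=z^{m/\ell_i}\in F,\qquad \delta_i(w)=wz_iw^{-1}-1\in B,\qquad \nu_z=1+z+\dots+z^{m-1}\in B.$$
The element $z$ on which $\delta_i(w)$ depends will be clear from context. Note that $z^m\in R$ and that $c(z^m)=\nu_zc(z)$ for $c\in Z(V)$. For a basis $X$ containing $z$, let
$$T(X,z)=\{1\}\cup\{x,\ x^{-1},\ zx\mid x\in X-z\}.$$
Each of these words involves at most one letter other than $z$. Hence
\begin{equation}\label{eq:T}
T(X,z)\subset A_x\cup A_y\quad\text{for all distinct }x,y\in X-z.
\end{equation}

\begin{definition}
The conditions $\star$ on the data are the following, for all $i$.
\begin{enumerate}
\item The prime $\ell_i$ divides neither $|[G,G]|$ nor $|G_j|$ for $j\neq i$.
\item If a subgroup of $G$ maps onto $G_i$, then the additive span of its image in $B$ contains $B_i$.
\item For every basis $X$ and every $z\in X$,
$$\sum_{w\in T(X,z)}B_i\,\delta_i(w)=B_i=\sum_{w\in T(X,z)}\delta_i(w)B_i.$$
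\item For every primitive $z$ and every maximal ideal $\m\subset\mcO$, we have $\nu_z\notin\m B$.
\end{enumerate}
\end{definition}

\begin{remark}\label{remark:star}
By condition 1, all conjugates of $z_i$ lie in $R_j$ for $j\neq i$. Therefore $\delta_i(w)\in B_i$, and every conjugate of $z_i$ commutes in $G$ with every conjugate of $z_j$. By condition 3, the image of $z_i$ in $G$ is nontrivial, so it has order $\ell_i$. By condition 2, the image of $G$ spans $B$ additively.
\end{remark}

\subsection{The technical theorems}

We determine the image of $\rho$ in two steps.

\begin{theorem}\label{thm:upper}
Assume $\star$. Then $H$ is a free $\mcO$-module of rank $(n-1)\rk V$, and $\rho(\Out(F))\subseteq\SL(H)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Assume $\star$. Then the image of $\Delta$ in $\GL(H)$ contains $\SL(H)$.
\end{theorem}

\section{Upper bound on the image}\label{section:upper}

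We use the standard fact that, for $n\geq 3$, the abelianization of $\Aut(F)$ has order two and is generated by the inversion of a letter.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The module $H$ is the cokernel of the coboundary map $V\to Z(V)\cong V^n$. Hence
\begin{equation}\label{eq:basechange}
H/\m H=\HH^1(F;V/\m V)
\end{equation}
for every maximal ideal $\m$. Since $G$ spans $B$, the module $V/\m V$ is irreducible of dimension greater than one, and so has no nonzero fixed vector. Thus the coboundary map is injective modulo every $\m$, and its cokernel is free of rank $(n-1)\rk V$.

Every automorphism of $F$ has determinant $\pm1$ on each $V_i$. All these modules have even rank, so its determinant on $V$ is $1$. Let $\iota$ invert the letter $x$ and fix the others. It acts on $Z(V)\cong V^n$ by a block diagonal matrix with one block $-\iota x^{-1}$ and all other blocks $\iota$. Each block has determinant $1$, as does the action on the coboundaries. So $\iota$ has determinant $1$ on $H$, and therefore so does every automorphism.
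\end{proof}

\section{Lower bound on the image}\label{section:lower}

We assume $\star$ throughout this section.

\subsection{A criterion for generating $\SL$}

For $u\in H$ and $\eta\in H^*$ with $\eta(u)=0$, let $\tau(u,\eta)$ be the transvection $h\mapsto h+\eta(h)u$. Given $\Gamma<\GL(H)$, call $\eta$ \textit{full} if $\tau(u,\eta)\in\Gamma$ for every $u\in\ker\eta$.

\begin{lemma}\label{lemma:gensl}
Suppose that the full functionals span $H^*$, and that there are full $\eta_1,\eta_2$ and vectors $u_1,u_2$ for which $(\eta_a(u_b))$ is the identity matrix. Then $\Gamma\supseteq\SL(H)$.
\end{lemma}
\begin{proof}
Adjoin a basis of $\ker\eta_1\cap\ker\eta_2$ to get a basis $u_1,\dots,u_N$ of $H$, with dual basis $\eta_1,\dots,\eta_N$. As $\mcO$ is Euclidean, its special linear groups are generated by elementary matrices. So $\Gamma$ contains the copy of $\SL_2(\mcO)$ which acts on $u_1,u_2$ and fixes the other $u_a$.

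Let $\eta$ be full. Some $\gamma$ in this copy of $\SL_2(\mcO)$ satisfies $\eta(\gamma u_1)=0$. The functional $\eta\circ\gamma$ is full, and it differs from $\eta$ by a combination of $\eta_1$ and $\eta_2$. Since $\eta_2$ is also full, the annihilator of $u_1$ is spanned by full functionals. On this annihilator, $\eta\mapsto\tau(u_1,\eta)$ is a homomorphism, and $\tau(u_1,\mu\eta)=\tau(\mu u_1,\eta)$ for $\mu\in\mcO$. Hence $\Gamma$ contains $\tau(\mu u_1,\eta_a)$ for all $a\neq1$ and all $\mu$. It also contains every $\tau(\mu u_a,\eta_1)$ with $a\neq 1$. The remaining elementary matrices are commutators of these.
\end{proof}

\subsection{Preliminary Lemmas}

The first lemma contains the two cocycle computations we need.

\begin{lemma}\label{lemma:cocycle}
Let $U$ be a $G$-module and $c\in Z(U)$.
\begin{enumerate}
\item Let $x$ be a letter and $r\in R\cap A_x$. The automorphism $\lambda$ which sends $x$ to $rx$ and fixes the other letters lies in $\Delta$, and $c\circ\lambda=c+d_x(c(r))$. Moreover, $c(grg^{-1})=gc(r)$ for all $g\in F$.
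\item Suppose $i\neq j$ and $c(z_i)=c(z_j)=0$. For every $w\in F$, the element $r=[z_i,wz_jw^{-1}]$ lies in $R$, and
$$c(r)=-(z_i-1)(wz_jw^{-1}-1)c(w).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from the cocycle identity, since $r$ acts trivially on $U$. For part 2, put $a=z_i$ and $b=wz_jw^{-1}$. Remark \ref{remark:star} gives $r\in R$. Applying $c$ to $ab=rba$ gives $c(r)=(a-1)c(b)-(b-1)c(a)$. Here $c(a)=0$ and $c(b)=(1-b)c(w)$.
\end{proof}

The next lemma says that $z_i$ and $z_j$ can be conjugated independently of one another inside any subgroup containing $z$.

\begin{lemma}\label{lemma:sylow}
Let $A<F$ contain the primitive element $z$, let $w,w'\in A$, and let $i\neq j$. There is $g\in A$, with trivial image in $G_k$ for all $k\neq i,j$, such that in $G$
$$gz_ig^{-1}=wz_iw^{-1},\qquad gz_jg^{-1}=w'z_jw'^{-1}.$$
In particular, $\delta_i(w)\delta_j(w')=g(z_i-1)(z_j-1)g^{-1}$ in $B$.
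\end{lemma}
\begin{proof}
We work in $G$. The subgroup $E=\langle z_i,wz_iw^{-1}\rangle$ lies in the image of $A$ and maps trivially to $G_k$ for $k\neq i$. It is contained in $[G,G]\langle z_i\rangle$, so by condition 1 its Sylow $\ell_i$-subgroups have order $\ell_i$. Thus some $g_i\in E$ conjugates $z_i$ into $\langle wz_iw^{-1}\rangle$. This cyclic group injects into $G/[G,G]$, so $g_iz_ig_i^{-1}=wz_iw^{-1}$. Define $g_j$ in the same way from $w'$. Then $g_i$ commutes with all conjugates of $z_j$, and $g_j$ commutes with all conjugates of $z_i$. Any lift of $g_ig_j$ to $A$ will do.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

There are three stages. The first shows that a $\Delta_z$-invariant group of cocycles contains all cocycles which vanish at $z$ and take values in a certain $B$-module. The second applies this with coefficients in $B$ to produce full functionals. The third applies it with coefficients in $V/\m V$ to show that these functionals span $H^*$.

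\subsubsection{Stage 1: Invariant groups of cocycles}

Fix a basis $X$, a letter $z\in X$, and a prime $p$. Let $U$ be a left $B$-module on which the integers prime to $p$ act invertibly. Let $W\subseteq Z_z(U)$ be a $\Z_{(p)}$-submodule which is stable under precomposition with $\Delta_z$. For $x\in X-z$, set
$$U_x=\{u\in U\mid d_x(gu)\in W\text{ for all }g\in A_x\}.$$
This is a $\Z_{(p)}[A_x]$-submodule of $U$. By part 1 of Lemma \ref{lemma:cocycle},
\begin{equation}\label{eq:values}
c(R\cap A_x)\subseteq U_x\quad\text{for all }c\in W.
\end{equation}

Call an index $i$ \textit{usable} if $\ell_i\neq p$. At least eight indices are usable. For such $i$, the operator
$$\varepsilon_i=1-\ell_i^{-1}\bigl(1+z_i+\dots+z_i^{\ell_i-1}\bigr)$$
on $U$ is idempotent. Each of $\varepsilon_i$ and $z_i-1$ is the product of the other with a polynomial in $z_i$ over $\Z_{(p)}$. Since $z\in A_x$, it follows that
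$$\varepsilon_i\varepsilon_jU_x=(z_i-1)(z_j-1)U_x\subseteq U_x.$$

\begin{claim}\label{claim:transport}
For distinct usable $i,j$, the subgroup $U_{ij}=\varepsilon_i\varepsilon_jU_x$ does not depend on $x\in X-z$.
\end{claim}
\begin{proof}
Let $x,y\in X-z$ be distinct, and put $b=yz_jy^{-1}$. Then $[z_i,b]\in R\cap A_x$. For $u\in U_y$, apply \eqref{eq:values} and part 2 of Lemma \ref{lemma:cocycle} to $c=d_y(u)$. This gives $(b-1)(z_i-1)u\in U_x$.

Let $Q$ be the image of $(z_i-1)U_y$ in the $A_x$-module $U/U_x$. We have shown that $b$ fixes $Q$ pointwise. Also $z_jQ=Q$, because $U_y$ is stable under $z$. Therefore $z_j$ acts on $Q$ in the same way as $z_jb^{-1}$. In $G$, the first of these elements has order $\ell_j$, while the second lies in $[G,G]$ and has order prime to $\ell_j$. So $z_j$ acts trivially on $Q$. This says $\varepsilon_i\varepsilon_jU_y\subseteq U_x$, and applying $\varepsilon_i\varepsilon_j$ again gives $\varepsilon_i\varepsilon_jU_y\subseteq\varepsilon_i\varepsilon_jU_x$. The claim follows by symmetry.
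\end{proof}

We write $BU_{ij}$ for the $B$-submodule generated by $U_{ij}$.

\begin{claim}\label{claim:enlarge}
If $i,j,k,l$ are distinct usable indices, then $\varepsilon_k\varepsilon_lBU_{ij}\subseteq U_{kl}$.
\end{claim}
\begin{proof}
Let $C<G$ be generated by those elements which centralize $z_i$ and $z_j$ and lie in the image of some $A_x$ with $x\in X-z$. By Claim \ref{claim:transport}, $C$ preserves $U_{ij}$. Given $w\in A_x$, take $g\in A_x$ from Lemma \ref{lemma:sylow} with $w'=w$. Then $g^{-1}w$ represents an element of $C$ which has the same image as $w$ in $G_a$ for all $a\neq i,j$. Since $n\geq3$, these free factors $A_x$ generate $F$. Hence $C$ maps onto $G_a$, and condition 2 shows that
$$B_aU_{ij}\subseteq U_{ij}\quad\text{for all }a\neq i,j.$$
The corresponding statement holds for $U_{kl}$.

The ring $B$ is additively spanned by products $\beta\beta'$, where $\beta\in B_iB_j$ and $\beta'$ lies in the product of the other $B_a$. For $u\in U_{ij}$, we have $\beta'u\in U_{ij}\subseteq U_x$. Thus
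$$\varepsilon_k\varepsilon_l\beta\beta'u=\beta\varepsilon_k\varepsilon_l\beta'u\in\beta U_{kl}\subseteq U_{kl},$$
as required.
\end{proof}

\begin{claim}\label{claim:saturate}
For distinct usable $i,j$, we have $Z_z(BU_{ij})\subseteq W$.
\end{claim}
\begin{proof}
Put $U^+=BU_{ij}$ and fix $x\in X-z$. We must show $d_x(U^+)\subseteq W$. Choose a third letter $y$, put $y'=x^{-1}y$, and let $X'$ be the basis obtained from $X$ by replacing $y$ with $y'$. We mark objects defined using $X'$ with a prime. Evaluating on letters gives
$$d'_x(u)=d_x(u)+d_y(u),\qquad d'_{y'}(u)=d_y(xu).$$
The first formula shows that
\begin{equation}\label{eq:three}
d_x(u)\in W\quad\text{if }u\in U_x\text{ or }u\in U_y\cap U'_x.
\end{equation}
Since $A'_{y'}=A_y$ contains $x$, the second shows that $U'_{y'}=U_y$. Claim \ref{claim:transport} for $X'$ then gives $U_{kl}\subseteq U'_x$ for all distinct usable $k,l$.

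Let $(A,U_A)$ be any of the pairs $(A_x,U_x)$, $(A_y,U_y)$, $(A'_x,U'_x)$. Suppose $w,w'\in A$, and let $k\neq l$ be usable indices other than $i,j$. With $g\in A$ as in Lemma \ref{lemma:sylow}, Claim \ref{claim:enlarge} gives
\begin{equation}\label{eq:two}
\delta_k(w)\delta_l(w')U^+=g\,\varepsilon_k\varepsilon_lU^+\subseteq gU_{kl}\subseteq U_A.
\end{equation}

Choose six usable indices other than $i,j$, and renumber so that they are $1,\dots,6$. For $k=1,2,3$, apply condition 3 to the basis $X$. For $k=4,5,6$, apply it to the basis obtained from $X$ by replacing $x$ with $y'$. Omitting $y'$ or $y$ from this last basis gives the free factors $A_x$ and $A'_x$ respectively. By \eqref{eq:T}, it follows that $U^+$ is a sum of subgroups
$$\delta_1(w_1)\cdots\delta_6(w_6)U^+,\qquad w_1,w_2,w_3\in A_x\cup A_y,\quad w_4,w_5,w_6\in A_x\cup A'_x.$$
The six operators commute and preserve $U^+$. If two of the $w_k$ lie in $A_x$, then this subgroup lies in $U_x$ by \eqref{eq:two}. Otherwise two of $w_1,w_2,w_3$ lie in $A_y$ and two of $w_4,w_5,w_6$ lie in $A'_x$, so the subgroup lies in $U_y\cap U'_x$. In both cases \eqref{eq:three} applies.
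\end{proof}

\subsubsection{Stage 2: Transvections in the image}

Let $\tilde\Gamma$ and $\Gamma$ be the images of $\Delta$ in $\GL(Z(V))$ and $\GL(H)$. Fix a basis $X$ and $z\in X$, and let $F$ act on $B$ by left multiplication. For $f\in Z_z(B)$, define an endomorphism $E_f$ of $Z(V)$ by
$$(E_fc)(w)=c(w)+f(w)\,c(z^m).$$
Since $f(z^m)=0$, we have $E_fE_{f'}=E_{f+f'}$.

\begin{claim}\label{claim:allE}
For every $f\in Z_z(B)$, we have $E_f\in\tilde\Gamma$.
\end{claim}
\begin{proof}
Let $W_0$ be the group of all $f$ with $E_f\in\tilde\Gamma$. For $\varphi\in\Delta_z$ we have $\varphi E_f\varphi^{-1}=E_{f\circ\varphi^{-1}}$, so $W_0$ is stable under $\Delta_z$. It suffices to show that $W_0$ and $Z_z(B)$ have the same localization at every prime $p$. We apply Stage 1 to $U=B\otimes\Z_{(p)}$ and $W=W_0\otimes\Z_{(p)}$.

Let $x\in X-z$ and $g\in A_x$. By Lemma \ref{lemma:cocycle}, precomposition with the automorphism $x\mapsto gz^mg^{-1}x$ is $E_{d_x(g)}$. Thus $U_x$ contains the image of every element of $A_x$. By Lemma \ref{lemma:sylow}, it follows that $\delta_i(w)\delta_j(w')\in BU_{ij}$ whenever $w,w'\in A_x$ and $i\neq j$ are usable.

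Choose three usable indices $i,j,k$ and distinct $x,y\in X-z$. By condition 3, the element $1\in B$ is a sum of left multiples of products $\delta_i(w)\delta_j(w')\delta_k(w'')$ with $w,w',w''\in T(X,z)$. By \eqref{eq:T}, two of these three words lie in $A_x$ or two lie in $A_y$. Hence $BU_{ij}+BU_{ik}+BU_{jk}$ contains $1$ and equals $U$. Claim \ref{claim:saturate} now gives $W=Z_z(U)$.
\end{proof}

Coboundaries vanish on $R$. So for primitive $z$ and $\xi\in V^*$, the formula
$$\eta_{z,\xi}([c])=\xi(c(z^m))=\xi(\nu_zc(z))$$
defines an element of $H^*$. Given $c\in Z_z(V)$, apply Claim \ref{claim:allE} to the cocycle $f$ defined by $f(w)v=\xi(v)c(w)$. We find that
\begin{equation}\label{eq:transv}
\tau([c],\eta_{z,\xi})\in\Gamma\quad\text{whenever }c(z)=0.
\end{equation}
By condition 4 and Smith normal form, for each letter $x$ there are $\xi_x\in V^*$ and $v_x\in V$ with $\xi_x(\nu_xv_x)=1$. Put $\eta_x=\eta_{x,\xi_x}$ and $u_x=[d_x(v_x)]$. Then
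\begin{equation}\label{eq:dual}
\eta_x(u_x)=1,\qquad\eta_x(u_y)=0\quad\text{for distinct letters }x,y.
\end{equation}

\begin{claim}\label{claim:full}
Every $\eta=\eta_{z,\xi}$ is full.
\end{claim}
\begin{proof}
Any class in $\ker\eta$ has the form $[c]+u$, where $c(z)=0$ and $u=[d_z(v)]$ for some $v\in V$. Then $\eta(u)=0$, and by \eqref{eq:transv} it suffices to show $\tau(u,\eta)\in\Gamma$. Choose $x\in X-z$. Applying \eqref{eq:transv} to $x$ and to $z$, we see that $\Gamma$ contains $\tau(u,\eta_x)$ and $\tau(u_x,\eta)$. Since $\eta_x(u_x)=1$ and $\eta(u)=0$, their commutator is $\tau(u,\eta)$.
\end{proof}

\subsubsection{Stage 3: The full functionals span}

Fix a maximal ideal $\m$, let $p$ be the characteristic of $\mcO/\m$, and put $\bar V=V/\m V$. Let $Z_0$ be the group of $c\in Z(\bar V)$ such that $c(w^m)=0$ for all primitive $w$. It contains the coboundaries and is stable under $\Delta$.

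\begin{claim}\label{claim:span}
Every $c\in Z_0$ is a coboundary.
\end{claim}
\begin{proof}
Fix a basis $X$, a letter $z$, and distinct usable indices $i,j$. The restriction of $c$ to $\langle z\rangle$ descends to $\langle z\rangle/\langle z^m\rangle$. There $z_i$ and $z_j$ generate a subgroup of order $\ell_i\ell_j$, which is prime to $p$. After subtracting a coboundary, we may therefore assume $c(z_i)=c(z_j)=0$.

Call $w\in F$ \textit{short} if its reduced word has at most three occurrences of letters other than $z$, counting inverses. We first prove that
\begin{equation}\label{eq:short}
c([z_i,wz_jw^{-1}])=0\quad\text{for all short }w.
\end{equation}
If some letter other than $z$ occurs exactly once in $w$, then replacing that letter with $w$ gives a new basis. If not, then $w$ involves at most one letter other than $z$. Since $n\geq3$, in either case there is a basis containing $z$, and a letter $x\neq z$ of that basis, with $w\in A_x$.

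Apply Stage 1 to this basis, with $U=\bar V$ and $W=Z_0\cap Z_z(\bar V)$. We have $d_x(v)(x^m)=\nu_xv$, so condition 4 gives $W\neq Z_z(\bar V)$. As $\bar V$ is a simple $B$-module, Claim \ref{claim:saturate} forces $U_{ij}=0$. Let $v$ be the left side of \eqref{eq:short}. Since $Z_0$ is stable under $\Delta$, part 1 of Lemma \ref{lemma:cocycle} gives $v\in U_x$. Part 2, together with Lemma \ref{lemma:sylow}, gives $g^{-1}v\in\varepsilon_i\varepsilon_j\bar V$ for some $g\in A_x$. Hence $g^{-1}v=\varepsilon_i\varepsilon_jg^{-1}v\in U_{ij}=0$. This proves \eqref{eq:short}.

Now let $F$ act affinely on $\bar V$ by $w*v=wv+c(w)$. Put $T=T(X,z)$, and for $k=i,j$ let $D_k=\langle wz_kw^{-1}\mid w\in T\rangle$. The commutators in \eqref{eq:short} lie in $R$, so they act as the identity. For $w,w'\in T$ and $g\in X\cup\{1\}$, the word $w^{-1}gw'$ is short. It follows that the affine actions of $D_i$ and $gD_jg^{-1}$ commute.

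By condition 3, we can write $1=\sum_{w\in T}\beta_w(b_w-1)$, where $\beta_w\in B_j$ and $b_w=wz_jw^{-1}$. For $a\in D_i$, commutation gives $(b_w-1)c(a)=(a-1)c(b_w)$. The linear action of $a$ commutes with $B_j$, so
$$c(a)=(a-1)\sum_{w\in T}\beta_wc(b_w).$$
Thus $D_i$ has a fixed point $o$. By condition 3, neither $D_i$ nor $D_j$ fixes a nonzero vector in the linear action, so each has at most one fixed point in the affine action. For $g\in X\cup\{1\}$, the group $gD_jg^{-1}$ commutes with $D_i$ and therefore fixes $o$. In particular $D_j$ fixes $o$, so $gD_jg^{-1}$ also fixes $g*o$, and uniqueness gives $g*o=o$. Hence $F$ fixes $o$, and $c$ is a coboundary.
\end{proof}

By \eqref{eq:basechange} and Claim \ref{claim:span}, the functionals $\eta_{z,\xi}$ have trivial common kernel on $H/\m H$ for every $\m$. Hence they span $H^*$. They are full by Claim \ref{claim:full}, and \eqref{eq:dual} supplies the remaining hypothesis of Lemma \ref{lemma:gensl}. This proves Theorem \ref{thm:lower}. \qed

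\section{Some finite groups and their representations}\label{section:groups}

We now construct data satisfying $\star$. The extra property in the next proposition will be used to detect a given outer automorphism.

\begin{prop}\label{prop:exist}
Let $\Omega$ be a finite set of nontrivial elements of $F$, and let $s\geq0$. There are data satisfying $\star$, with $\rk V$ arbitrarily large, for which the following holds. Let $z$ be primitive, and let $\Psi\subset\Aut(F)$ be a set of at most $s$ automorphisms $\psi$, each satisfying $z^{-1}\psi(z)\in\Omega$. Then for every maximal ideal $\m$, the image of $\nu_z$ in $B/\m B$ is not in the linear span of the images of the $\nu_z\psi$ for $\psi\in\Psi$.
\end{prop}

\subsection{Simple groups which span a matrix ring}

Over $\Z$, we use the following facts about Thompson's sporadic simple group $\mathrm{Th}$. It has no outer automorphisms \cite{Atlas}, it acts faithfully on $\Z^{248}$ \cite{Thompson}, and it has no nontrivial representation of degree less than $248$ over any field \cite{Atlas,Jansen}. The irreducibility of this lattice modulo every prime goes back to Thompson.

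\begin{lemma}\label{lemma:seed}
There are a nonabelian finite simple group $S$ and an $\mcO[\Aut(S)]$-module $\Lambda$, free of finite positive even rank over $\mcO$, such that the image of $S=\Inn(S)$ spans $\End_\mcO(\Lambda)$ additively.
\end{lemma}
\begin{proof}
For $\mcO=\Z$, take $S=\mathrm{Th}$ and $\Lambda=\Z^{248}$. Suppose $\Lambda\otimes\overline\F_p$ were reducible. Then its composition factors would be trivial, so the image of $S$ modulo $p$ would be a $p$-group. Finite subgroups of the kernel of $\GL_{248}(\Z)\to\GL_{248}(p)$ are also $p$-groups, so this is impossible. By Burnside's theorem, $\Z[S]\to\End(\Lambda)$ is surjective modulo every prime, and so it is surjective. For $\mcO=\F_p$, use $\Lambda/p\Lambda$.

Now let $\mcO=\F_q$ have characteristic $p$, with $q\neq p$. Let $\gamma$ generate $\F_q^\times$, and choose $\zeta\in\overline\F_q$ with $\zeta+\zeta^{-1}=\gamma$. Since $\gamma\notin\F_p$, we have $\zeta^4\neq1$. By Dirichlet's theorem, there are a prime $r\geq5$ with $r\neq p$ and a surjective homomorphism $\chi\colon\F_r^\times\to\langle\zeta\rangle$. Let $S=\PSL_2(r)$, so that $\Aut(S)=\PGL_2(r)$. Regard $\chi$ as a character of the upper triangular subgroup of $\PGL_2(r)$ by applying it to the ratio of the diagonal entries. Let $I$ be the induced module, consisting of the functions $f\colon\PGL_2(r)\to\overline\F_q$ with $f(bg)=\chi(b)f(g)$ for upper triangular $b$. Its dimension $r+1$ is even.

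We check that $S$ acts irreducibly on $I$. A nonzero $S$-submodule contains some $f$ with $f(1)\neq0$. By averaging, we may take $f$ to be fixed by the upper unitriangular group, which has order $r$. The fixed space of that group has a basis $f_1,f_2$, where $f_1$ is supported on the upper triangular subgroup and $f_2$ on its complement. Choose $a$ with $\chi(a)=\zeta$. The element $\operatorname{diag}(a,a^{-1})\in S$ multiplies $f_1$ and $f_2$ by the distinct scalars $\zeta^2$ and $\zeta^{-2}$. So the submodule contains $f_1$, whose translates span $I$.

Counting fixed points on the projective line shows that each trace of $\PGL_2(r)$ on $I$ is $0$, $1$, $r+1$, or of the form $\zeta^j+\zeta^{-j}$. These lie in $\F_q$. An absolutely irreducible representation of a finite group in positive characteristic can be realized over the field generated by its traces \cite[Theorem 9.14]{Isaacs}. So $I$ has an $\F_q$-form $\Lambda$.

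Let $D\subseteq\End_{\F_q}(\Lambda)$ be the additive span of $S$. By Burnside's theorem, its $\F_q$-span is the whole matrix ring. Therefore $D$ has zero radical, and its center is a field $k$ of scalars. Thus $D$ is a matrix ring over $k$, and $D\otimes_k\F_q\cong\End_{\F_q}(\Lambda)$. The traces of elements of $S$ then lie in $k$. One of these traces is $\zeta^2+\zeta^{-2}=\gamma^2-2$. The order of $\gamma^2$ is at least $(q-1)/2>\sqrt q-1$, so $k=\F_q$. Hence $D=\End_{\F_q}(\Lambda)$.
\end{proof}

Fix such $S$ and $\Lambda$. We record two consequences of the lemma.

\begin{remark}\label{remark:seed}
The additive span of the $g-1$ for $g\in S$ is an ideal of $\End_\mcO(\Lambda)$ with commutative quotient. As $\rk\Lambda\geq2$, it is the whole ring. Also, $S$ acts nontrivially, hence faithfully, on each $\Lambda/\m\Lambda$. An element of $\Aut(S)$ acting there as a scalar centralizes $S$, and so is trivial.
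\end{remark}

\subsection{Wreath products}

For $h\geq5$, let $M=S\wr\Alt(h)$, and let $e$ be its exponent. The only normal subgroups of $M$ are $1$, $S^h$, and $M$. For a prime $\ell>|M|$, let
$$L_\ell=M\wr(\Z/\ell\Z)=M^\ell\rtimes\langle t\rangle,$$
where coordinates are indexed by $\Z/\ell\Z$ and $(tut^{-1})_j=u_{j-1}$. The subgroup $S^{h\ell}$ has trivial centralizer in $L_\ell$, and it is the unique minimal normal subgroup. The exponent of $L_\ell$ is $e\ell$. Let $\mcK_\ell$ be the set of normal subgroups $K\lhd F$ with $F/K\cong L_\ell$. This set is finite and is permuted by $\Aut(F)$.

\begin{lemma}\label{lemma:wreath}
Suppose $u\in M^\ell$ is supported in an interval $[a,b]$ with $0<b-a<\ell/2$, that its entries generate $M$, and that $[u_a,u_b]\notin S^h$. Then $\langle t,u\rangle=L_\ell$. Moreover, for all sufficiently large $\ell$, there is $\sigma\in M^\ell$ with $\langle t,\sigma t\sigma^{-1}\rangle=L_\ell$.
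\end{lemma}
\begin{proof}
The shifts of $u$ generate a subgroup of $M^\ell$ which projects onto every coordinate. The commutator of $u$ with its shift by $b-a$ is supported at the single coordinate $b$, and its entry there normally generates $M$. So the subgroup contains one factor $M$, and hence all of them.

Choose generators $g_1,\dots,g_k$ of $M$ with $[g_1,g_k^{-1}]\notin S^h$. Let $\sigma_{2j}=g_j$ for $1\leq j\leq k$, and let the other entries of $\sigma$ be $1$. Then $[\sigma,t]$ is supported in $[2,2k+1]$, with entries $g_1,g_1^{-1},\dots,g_k,g_k^{-1}$. For large $\ell$, the first statement applies to it.
\end{proof}

\begin{lemma}\label{lemma:count}
Given $\Omega$, we can choose $h$ so that the following holds for all sufficiently large primes $\ell$. If $w\in\Omega$, or if $w=z^j$ with $z$ primitive and $e\ell\nmid j$, then $w\notin K$ for at least $2^\ell$ subgroups $K\in\mcK_\ell$.
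\end{lemma}
\begin{proof}
Consider homomorphisms $F\to L_\ell$ which send two given letters to a given generating pair. Distinct homomorphisms of this kind have distinct kernels, since an automorphism of $L_\ell$ fixing a generating pair is trivial.

Suppose $w=z^j$ with $e\ell\nmid j$, and extend $z$ to a basis. Send two other letters to a generating pair, and send $z$ to any $g$ with $g^j\neq1$. There are at least $|M|^{\ell-1}\geq2^\ell$ choices of $g$. Indeed, if $\ell\nmid j$, then any $g\notin M^\ell$ works. If $e\nmid j$, then any $g\in M^\ell$ with a suitable first entry works.

For $w\in\Omega$, fix a basis containing distinct letters $x,y,z$, and let $|w|$ denote word length. Consider homomorphisms $\Phi$ which send $z$ to $t$ and the other letters into $M^\ell$. If the exponent sum of $z$ in $w$ is nonzero, then $\Phi(w)\neq1$ once $\ell>|w|$. Otherwise $w$ is a nontrivial word in the elements $z^jvz^{-j}$, where $v\neq z$ is a letter and $|j|\leq|w|$. The entry $\Phi(w)_0$ is that word evaluated at the entries $\Phi(v)_{-j}$. Free groups are residually finite, and each finite group embeds in all large alternating groups. So for large $h$, we can prescribe these entries in $\Alt(h)$ so that $\Phi(w)_0\neq1$. Fix one $h$ that works for all of $\Omega$.

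In either case, by adjoining a number of entries independent of $\ell$, we can complete $\Phi(x)$ to an element satisfying the hypotheses of Lemma \ref{lemma:wreath} for large $\ell$. Then $\Phi(z)$ and $\Phi(x)$ generate $L_\ell$. At least $\ell-2|w|-1$ entries of $\Phi(y)$ remain arbitrary, and $|M|^{\ell-2|w|-1}\geq2^\ell$ for large $\ell$.
\end{proof}

\subsection{The modules $V_i$}

Fix $h$ as in Lemma \ref{lemma:count}. Choose distinct primes $\ell_1,\dots,\ell_9>|M|$ which are large enough for Lemmas \ref{lemma:wreath} and \ref{lemma:count} and which satisfy
\begin{equation}\label{eq:large}
2^{\ell_i}>4e\ell_i(s+1).
\end{equation}
Let $m=e\ell_1\cdots\ell_9$ and $R_i=\bigcap_{K\in\mcK_{\ell_i}}K$, and put $\mcK=\bigcup_i\mcK_{\ell_i}$. We view $G$ as a subgroup of $\prod_{K\in\mcK}F/K$. The order of $G_j$ divides a power of $\ell_j|M|$, and the order of $[G,G]$ divides a power of $|M|$. So condition 1 holds.

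Let $P_K$ be the minimal normal subgroup of $F/K$, placed in the coordinate $K$ of the product. The next lemma is a version of Hall's lemma on products of simple quotients \cite{Hall}.

\begin{lemma}\label{lemma:hall}
Let $D<F$ and $K\in\mcK_{\ell_i}$. Suppose that $DK=F$, and that $D\cap K'\not\subseteq K$ for every other $K'\in\mcK_{\ell_i}$. Then the image of $D$ in $G$ contains $P_K$. If $DR_i=F$, then this holds for every $K\in\mcK_{\ell_i}$.
\end{lemma}
\begin{proof}
For $K'\in\mcK_{\ell_j}$ with $j\neq i$, we also have $D\cap K'\not\subseteq K$, since $\ell_i$ does not divide $|F/K'|$. So for every $K'\in\mcK-K$, the image of $D\cap K'$ in $F/K$ is a nontrivial normal subgroup and contains $P_K$. Take an iterated commutator of all these subgroups $D\cap K'$. It lies in every $K'\neq K$, and its image in $F/K$ still contains the perfect group $P_K$. This proves the first statement.

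Suppose $DR_i=F$. Then $DK=F$ and $K'=(D\cap K')R_i$ for all $K,K'\in\mcK_{\ell_i}$. If $K'\neq K$, then $K'\not\subseteq K$, and so $D\cap K'\not\subseteq K$.
\end{proof}

In particular, $P_K$ is a minimal normal subgroup of $G$, with centralizer $K/R$. Any other minimal normal subgroup centralizes $P_K$. So $P_K$ is the only one not contained in $K/R$, and $\varphi(P_K)=P_{\varphi(K)}$ for $\varphi\in\Aut(F)$. Hence $\Aut(F)$ preserves
$$P_i=\prod_{K\in\mcK_{\ell_i}}P_K\cong S^{J_i},\qquad |J_i|=h\ell_i|\mcK_{\ell_i}|.$$
The group $\Aut(S^{J_i})=\Aut(S)\wr\Sym(J_i)$ acts on $\Lambda^{\otimes J_i}$, with $\Sym(J_i)$ permuting the tensor factors. We define
$$V_i=\Lambda^{\otimes J_i},$$
with $\Aut(F)$ acting through $\Aut(P_i)$. This module has even rank. Since $P_i$ injects into $G_i$, an automorphism inducing the identity on $G_i$ acts trivially on $V_i$. We now have all the data of Section \ref{section:conditions}.

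The subgroup $P_i$ acts factor by factor on $V_i$ and trivially on the other $V_j$. By Lemma \ref{lemma:seed}, its additive span in $B$ is $B_i$. Condition 2 therefore follows from Lemma \ref{lemma:hall}.

\begin{lemma}\label{lemma:cond3}
Condition 3 holds.
\end{lemma}
\begin{proof}
Fix $X$, $z$, and $i$. Write $L=L_{\ell_i}$ and $D=\langle wz_iw^{-1}\mid w\in T(X,z)\rangle$. With $\sigma$ as in Lemma \ref{lemma:wreath}, define $\Phi\colon F\to L$ by $\Phi(z)=t$ and $\Phi(x)=\sigma$ for all $x\in X-z$. Let $K=\ker\Phi$. The element $t'=\Phi(z_i)$ generates $\langle t\rangle$. So $L$ is generated by $t'$ and $\sigma t'\sigma^{-1}$, and, after conjugating, also by $t'$ and $\sigma^{-1}t'\sigma$. In particular, $K\in\mcK_{\ell_i}$ and $DK=F$.

Suppose $K'\in\mcK_{\ell_i}$ and $D\cap K'\subseteq K$. Then $D/(D\cap K')$ injects into $F/K'$ and surjects onto $F/K$, and both maps are isomorphisms by comparing orders. So there is a surjection $\Phi'\colon F\to L$ with kernel $K'$ which agrees with $\Phi$ on $D$. Let $x\in X-z$. Evaluating on $z_i$, $xz_ix^{-1}$, and $x^{-1}z_ix$, we see that conjugation by $\Phi'(x)$ agrees with conjugation by $\sigma$ on both $t'$ and $\sigma^{-1}t'\sigma$. As $L$ has trivial center, $\Phi'(x)=\sigma$. Evaluating on $(zx)z_i(zx)^{-1}$, we then see that conjugation by $\Phi'(z)$ agrees with conjugation by $t$ on $\sigma t'\sigma^{-1}$. Both fix $t'$, so $\Phi'(z)=t$. Thus $K'=K$.

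By Lemma \ref{lemma:hall}, the image of $D$ contains $P_K$, and hence a simple factor of $P_i$. By Remark \ref{remark:seed}, the image in $B_i$ of the augmentation ideal of $\Z[D]$ contains $1$. That ideal is generated, both as a left ideal and as a right ideal, by the elements $wz_iw^{-1}-1$ with $w\in T(X,z)$.
\end{proof}

\subsection{Linear independence in a tensor product}

Fix a maximal ideal $\m$ and put $\bar\Lambda=\Lambda/\m\Lambda$. The \textit{support} of $g\in\Aut(S^J)$ is the set of $a\in J$ such that $g$ does not fix the $a$th factor pointwise.

\begin{lemma}\label{lemma:indep}
Suppose each of $g_1,\dots,g_k\in\Aut(S^J)$ has support of size greater than $4k$. There is a linear functional $\theta$ on $\End(\bar\Lambda^{\otimes J})$ with $\theta(1)=1$ and $\theta(g_j)=0$ for all $j$.
\end{lemma}
\begin{proof}
Successively choose $a_j$ in the support of $g_j$ so that, with $b_j=g_j(a_j)$, the sets $\{a_j,b_j\}$ are pairwise disjoint. At step $j$, at most $4(j-1)$ choices are excluded. There is $\alpha_j\in\Aut(S)$ such that $g_j(\bigotimes_av_a)$ has the factor $\alpha_jv_{a_j}$ in position $b_j$.

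Choose nonzero $v_a\in\bar\Lambda$ so that $\alpha_jv_{a_j}$ and $v_{b_j}$ are linearly independent for each $j$. If $a_j\neq b_j$, this is possible since $\dim\bar\Lambda\geq2$. If $a_j=b_j$, it is possible since $\alpha_j\neq1$ is not a scalar, by Remark \ref{remark:seed}. Now choose functionals $\xi_a$ with $\xi_a(v_a)=1$ for all $a$ and $\xi_{b_j}(\alpha_jv_{a_j})=0$ for all $j$. Set $\theta(f)=(\bigotimes_a\xi_a)(f(\bigotimes_av_a))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
We have checked conditions 1, 2, and 3, and $\rk V$ tends to infinity with the $\ell_i$. Condition 4 is the case $\Psi=\emptyset$ of the last assertion of the proposition, so only that assertion remains.

Fix $i$, and consider the automorphisms of $P_i$ induced by
$$\ad(z^j)\quad(0<j<e\ell_i)\qquad\text{and}\qquad\ad(z^j)\psi\quad(0\leq j<e\ell_i,\ \psi\in\Psi).$$
There are at most $e\ell_i(s+1)$ of them. Let $K\in\mcK_{\ell_i}$, and recall that the centralizer of $P_K$ is $K/R$. If $z^j\notin K$, then $\ad(z^j)$ does not fix $P_K$ pointwise. If $\psi'=\ad(z^j)\psi$ fixes $P_K$ pointwise, then $z$ and $\psi'(z)$ act on $P_K$ by the same conjugation, and so $z^{-1}\psi'(z)\in K$. This element is conjugate to $z^{-1}\psi(z)\in\Omega$. By Lemma \ref{lemma:count}, each automorphism in our list therefore has support of size at least $2^{\ell_i}$.

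By \eqref{eq:large} and Lemma \ref{lemma:indep}, there is a functional $\theta_i$ on $B_i/\m B_i$ which vanishes on the list and satisfies $\theta_i(1)=1$. Let $\theta=\theta_1\otimes\dots\otimes\theta_9$. Since $z^{e\ell_i}$ acts trivially on $V_i$, we have $\theta(z^j\psi)=0$ for all $j$ and all $\psi\in\Psi$. Also $\theta(z^j)=0$ unless every $e\ell_i$ divides $j$, that is, unless $m$ divides $j$. Hence $\theta(\nu_z)=1$ and $\theta(\nu_z\psi)=0$.
\end{proof}

\section{Proof of the Main Theorems}\label{section:proofs}

We need a well-known strengthening of Grossman's observation that an automorphism of $F$ preserving every conjugacy class is inner \cite{Grossman}. We include the short proof.

\begin{lemma}\label{lemma:inner}
If $\varphi\in\Aut(F)$ sends every primitive element to a conjugate of itself, then $\varphi$ is inner.
\end{lemma}
\begin{proof}
Let $x,y$ be distinct letters. We may assume $\varphi(x)=x$. Write $\varphi(y)=x^auyu^{-1}x^{-a}$, where the reduced word $u$ neither begins with $x^{\pm1}$ nor ends with $y^{\pm1}$. Then $xy$ is conjugate to the cyclically reduced word $xuyu^{-1}$, so $u=1$. After a further conjugation, $\varphi$ fixes both $x$ and $y$. For any other letter $v$, the same argument gives $\varphi(v)=x^bvx^{-b}=y^{b'}vy^{-b'}$ for some $b,b'$, which forces $\varphi(v)=v$.
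\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each element of $\Sigma$, choose a representative $\varphi\in\Aut(F)$. By Lemma \ref{lemma:inner}, there is a primitive $z=z_\varphi$ such that $\varphi(z)$ is not conjugate to $z$. Extend $z$ to a basis. Expanding $\varphi^{-1}(z)$ in this basis and using the cocycle identity, we find elements $w_1,\dots,w_k\in F$ and signs such that
$$d_z(u)\bigl(\varphi^{-1}(z)\bigr)=\sum_{j=1}^k\pm w_ju$$
for every element $u$ of every $F$-module. Let $\Psi_\varphi$ be the set of automorphisms $\psi_j=\varphi\circ\ad(w_j)$. Each $\psi_j(z)$ is conjugate to $\varphi(z)$, so $z^{-1}\psi_j(z)\neq1$. Let $\Omega$ be the set of all these elements $z^{-1}\psi_j(z)$ as $\varphi$ varies, and let $s$ bound the sizes of the sets $\Psi_\varphi$.

Take data from Proposition \ref{prop:exist}. By Theorems \ref{thm:upper} and \ref{thm:lower}, $\rho$ maps $\Out(F)$ onto $\SL(H)\cong\SL_N(\mcO)$, where $N=(n-1)\rk V$ can be made arbitrarily large.

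Suppose that one of our $\varphi$ acts on $H/\m H$ as a scalar $\mu$, which is necessarily nonzero. For $v\in V/\m V$, the cocycles $\varphi\,d_z(v)$ and $\mu\,d_z(v)$ then differ by a coboundary, so they agree at $z^m$. This says that
$$\sum_{j=1}^k\pm\nu_z\psi_jv=\mu\,\nu_zv\quad\text{for all }v\in V/\m V,$$
contradicting Proposition \ref{prop:exist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Apply Theorem \ref{thm:main} with $\mcO=\F_q$ to the set of elements $\alpha^{-1}\beta$, where $\alpha,\beta\in\Sigma$ are distinct. Then divide $\SL_N(q)$ by its center.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Apply Theorem \ref{thm:main} with $\mcO=\Z$ to a nontrivial element of $\mathcal N$. Then $\rho(\mathcal N)$ is normal in $\SL_N(\Z)$. By a theorem of Bass \cite[Theorem 4.2]{Bass}, for each normal subgroup of $\SL_N(\Z)$ with $N\geq3$, there is an ideal $\mathfrak a\subseteq\Z$ such that the subgroup consists of matrices which are scalar modulo $\mathfrak a$ and contains all elementary matrices with off-diagonal entry in $\mathfrak a$. For $\rho(\mathcal N)$, this ideal lies in no maximal ideal. So $\mathfrak a=\Z$, and $\rho(\mathcal N)=\SL_N(\Z)$.
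\end{proof}

\subsection{Other quotients}

The dimensions we obtain are very large and sparse. Over $\Z$, they have the form $(n-1)\cdot248^a$ with $a=|J_1|+\dots+|J_9|$. We do not know the least $N>n$ for which $\Out(F_n)$ surjects onto $\SL_N(\Z)$, and the construction gives no groups of Lie type other than the linear ones. It would also be interesting to know whether the mapping class group of a closed surface of genus $g\geq3$ surjects onto $\Sp_{2N}(\Z)$ for some $N>g$. Invariant coefficients can be built for surface groups in the same way, but our proof of the lower bound depends on the automorphisms $x\mapsto rx$, which have no direct analogue there.

\end{document}
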